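\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

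\title[Hecke points on subvarieties]{Equidistribution of Hecke points on algebraic subvarieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The sublattices of $\F_q[t]^n$ with quotient $\F_q[t]/(f)$ are indexed by the points of $\PP^{n-1}$ modulo $f$. For $n\geq 3$ and $f$ squarefree, we prove that the sublattices indexed by any geometrically irreducible subvariety not contained in a hyperplane equidistribute in the space of lattices as $\deg f\to\infty$. The field $\F_q$ is fixed, and large in terms of $n$ and the degree of the subvariety. We obtain a power saving, and we allow weights given by trace functions, which gives a higher rank function field analogue of a theorem of Fouvry, Kowalski and Michel. As an application, we count points of small height on an arbitrary such variety modulo a prime, in a range that for curves lies beyond the reach of the completion method.
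\end{abstract}

\maketitle

\section{Introduction}

Clozel, Oh and Ullmo \cite{COU} and Goldstein and Mayer \cite{GM} showed that the sublattices of $\mathbb Z^n$ of prime index $p$, rescaled to have covolume one, equidistribute in $\SL_n(\mathbb R)/\SL_n(\mathbb Z)$. These \emph{Hecke points} are indexed by $\PP^{n-1}(\F_p)$, and one can ask whether their position in the space of lattices is independent of the algebraic geometry of the indexing set. For $n=2$, Fouvry, Kowalski and Michel \cite{FKM} proved a result of this kind for Hecke points weighted by a trace function. For $n\geq3$ there is also a sparse problem, because $\PP^{n-1}$ has proper subvarieties of positive dimension. A curve, for instance, carries only about $p$ of the roughly $p^{n-1}$ Hecke points. Do these equidistribute?

In this paper, we solve the sparse problem and the weighted problem together, for every $n\geq3$, with $\mathbb Z$ replaced by $R=\F_q[t]$ and $q$ large. We first define the objects involved.

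\begin{definition}
Let $G=\SL_n(\F_q((t^{-1})))$ and $\Gamma=\SL_n(R)$. The \emph{space of lattices} is $\X=G/\Gamma$, where $g\Gamma$ corresponds to the lattice $gR^n$, and $\mu$ is its invariant probability measure. The \emph{degree} of a vector or matrix is the largest degree in $t$ of its entries. For $r\geq1$, let $G_r=\{g\in G:\deg(g-1)\leq-r\}$. These compact open subgroups form a basis of neighborhoods of the identity.
\end{definition}

\begin{definition}\label{hecke-point}
Let $f\in R$ be monic and squarefree of degree $N$, and put $|f|=q^N$. Fix a diagonal matrix $\alpha$ over $\F_q(t)$ of determinant $f$, whose diagonal entries have degree $\lfloor N/n\rfloor$ or $\lceil N/n\rceil$. For $x\in\PP^{n-1}(R/f)$, let
\[\Lambda_x=\{v\in R^n: x_1v_1+\dots+x_nv_n\equiv0\bmod f\}.\]
The \emph{Hecke point} of $x$ is $\lambda_x=\alpha^{-1}\Lambda_x\in\X$.
\end{definition}

The matrix $\alpha$ takes the place of the scalar $p^{1/n}$.

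\begin{definition}
A \emph{nondegenerate variety $Z$ modulo $f$} is a choice, for each monic prime $\varpi\mid f$, of a geometrically integral closed subvariety $Z_\varpi\subseteq\PP^{n-1}_{R/\varpi}$ not contained in a hyperplane. We put $\deg Z=\max_\varpi\deg Z_\varpi$ and $Z(R/f)=\prod_\varpi Z_\varpi(R/\varpi)$.
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{main}
For each $n\geq3$ there is $\delta\in(0,1)$, and for each $d$ there is $q_0=q_0(n,d)$, with the following property. Let $q\geq q_0$, let $f$ be monic and squarefree, and let $Z$ be a nondegenerate variety modulo $f$ of degree at most $d$. Let $\varphi\colon\X\to\mathbb C$ be bounded and invariant under $G_r$ for some $r\leq1+\delta\deg f$. Then
\[\frac1{\#Z(R/f)}\sum_{x\in Z(R/f)}\varphi(\lambda_x)=\int_\X\varphi\,d\mu+O_{n,d,q}\big(|f|^{-\delta}\|\varphi\|_\infty\big).\]
\end{theorem}

There is no condition on the characteristic, on the singularities of $Z$, or on the coefficients of its equations. The condition on hyperplanes cannot be dropped: if $Z$ lies in $\{x_1=0\}$, then every $\Lambda_x$ contains $(1,0,\dots,0)$, and all the mass escapes to the cusp.

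We prove Theorem \ref{main} in a weighted form. The conductor appearing in it is a geometric invariant, given in Definition \ref{conductor}, which equals $2$ for the constant sheaf.

\begin{theorem}\label{twisted}
One can choose $\delta$ and $q_0$ in Theorem \ref{main} so that the following also holds. For each $\varpi\mid f$, let $K_\varpi$ be a constructible $\Ql$-sheaf on $\PP^{n-1}_{R/\varpi}$, mixed of weights $\leq0$, with $\cond(K_\varpi)\leq d$. Let $t_K$ be the product of their trace functions. Then
\[\frac1{\#Z(R/f)}\sum_{x\in Z(R/f)}t_K(x)\Big(\varphi(\lambda_x)-\int_\X\varphi\,d\mu\Big)\ll_{n,d,q}|f|^{-\delta}\|\varphi\|_\infty.\]
\end{theorem}

We show that the weighted Hecke measure is nearly invariant under $G$. The measure of a translate of a small ball is a trace of Frobenius on the cohomology of a product $S$ of $N$ conjugates of the $Z_\varpi$. The main geometric step (Proposition \ref{codimension} and Lemma \ref{smoothness}) is that the map from $S$ to the moduli of vector bundles with level structure is submersive outside a set of codimension proportional to $N$. As a result, many of the top cohomology groups are locally constant as the ball is translated. An orthogonality argument proves near invariance for an average translate, and local constancy carries it to every translate. This gives estimates over all extensions of $\F_q$ with uncontrolled constants. We convert them into estimates over $\F_q$ using a Betti number bound that is exponential in $N$.

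Several ingredients come from earlier work. The plan of deforming a sum by translation, bounding the support of the vanishing cycles, and treating the generic member separately is that of Sawin and Shusterman \cite{SS}, who use it for sums of trace functions over short intervals. Comparing the degree of a subspace with its local weights, as we do in Proposition \ref{codimension}, is familiar from the semistability of filtered vector spaces \cite{FW}. The orthogonality argument is a form of the usual proof of decay of matrix coefficients in higher rank \cite{HT}. We deduce the Betti number bound from Sawin's theorem \cite{Sawin} bounding stalks of perverse sheaves by polar multiplicities. For constant coefficients, Katz's bounds \cite{Katz} could be used in its place. The general bounds of \cite{SFFK} grow too quickly with the dimension for our purpose.

\subsection{Application to small solutions of congruences}

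Let $f$ be irreducible. The \emph{height} $\hgt(x)$ of $x\in\PP^{n-1}(R/f)$ is the least degree of a vector in $R^n$ whose reduction represents $x$. The geometry of numbers gives $\hgt(x)\leq(1-1/n)\deg f$ for every $x$. We can count points of $Z$ whose height is smaller than this by a fixed proportion.

\begin{corollary}\label{heights}
In the setting of Theorem \ref{main}, suppose that $f$ is irreducible. For every integer $H\geq(1-\frac1n-\frac\delta{2n})\deg f$,
\[\frac{\#\{x\in Z(R/f):\hgt(x)\leq H\}}{\#Z(R/f)}=\big(1+O_{n,d,q}(|f|^{-\delta/2})\big)\frac{\#\{x\in\PP^{n-1}(R/f):\hgt(x)\leq H\}}{\#\PP^{n-1}(R/f)}.\]
\end{corollary}

For example, once $\deg f$ is large, every absolutely irreducible ternary form modulo $f$ of degree between $2$ and $d$ has $\gg|f|^{1-\delta/2}$ projectively distinct zeros of size $O(|f|^{2/3-\delta/6})$.

Let us compare these results with earlier ones. The general method for counting solutions of congruences in a box is completion, combined with Deligne's bounds; see \cite{Fouvry}. For the cone over a curve, the complete sums have size $|f|$, so the method needs a box of side greater than $|f|^{1-1/n}$. Corollary \ref{heights} passes this threshold. In smaller boxes, upper bounds are known for special curves; see \cite{CCG,KM}.

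Methods for sparse equidistribution, such as those of Venkatesh \cite{Venkatesh} and of Einsiedler, Mozes, Shah and Shapira \cite{EMSS}, rely on a group acting on the sparse set. A general subvariety has no such symmetry. A bound for Hecke eigenvalues is not enough on its own, since even a subset of positive density in a Hecke orbit need not equidistribute. We know of no earlier result for a general plane curve, over either $\mathbb Z$ or $\F_q[t]$. Cohomological methods were used for equidistribution in the space of rank two bundles on $\PP^1$ by Shende and Tsimerman \cite{ST} and Sawin \cite{Sawin}, for torus orbits. As in those works, we need $q$ to be large, and our method gives nothing over $\mathbb Z$.

\section{Terminology}

Let $k$ be an algebraic closure of $\F_q$ and let $p$ be its characteristic. Sheaves are constructible $\Ql$-sheaves, with $\ell\neq p$. Traces and weights are taken with respect to a fixed isomorphism $\Ql\cong\mathbb C$. For a complex $P$ on a variety $Y$ over $k$, we write $b_c(Y,P)=\sum_i\dim H^i_c(Y,P)$.

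For $Y$ smooth, $CC(P)$ denotes Saito's characteristic cycle \cite{Saito}, a conical cycle of dimension $\dim Y$ on $T^*Y$. For $\ell$-adic coefficients it is defined by reducing an integral model \cite{UYZ}. We write $\PP CC(P)$ for its projectivization. We use the following facts from \cite[Sections 5 and 7]{Saito} and \cite{SaitoProduct}.
\begin{itemize}
\item If $P$ is perverse, then $CC(P)$ is effective, and the multiplicity of the zero section is the generic rank of $P$.
\item The formation of $CC$ commutes with smooth pullback, pushforward by closed immersions, restriction to general linear sections, and external products.
\item If $Y$ is projective, then $\chi(Y,P)$ is the intersection number of $CC(P)$ with the zero section.
\item Identify the projectivized cotangent bundles of $\PP^L$ and of its dual with the incidence variety. Then a complex on $\PP^L$ and its Radon transform have the same projectivized characteristic cycle.
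\end{itemize}

\begin{definition}[{\cite[Definition 1.3]{Sawin}}]
Let $C$ be a conical cycle of dimension $\dim Y$ on $T^*Y$, and let $y\in Y$. For $0\leq i<\dim Y$, choose near $y$ a subbundle $V\subseteq T^*Y$ of rank $i+1$ whose fiber at $y$ is general. The \emph{polar multiplicity} $\gamma^i_C(y)$ is the multiplicity at $y$ of the pushforward of $\PP(C)\cap\PP(V)$ to $Y$. For $i=\dim Y$, it is the multiplicity of the zero section in $C$.
\end{definition}

\begin{theorem}[{Sawin \cite[Theorem 1.4]{Sawin}}]\label{stalks}
If $P$ is a perverse sheaf on a smooth variety $Y$ over $k$, then $\dim\mathcal H^{-i}(P)_y\leq\gamma^i_{CC(P)}(y)$ for $0\leq i\leq\dim Y$ and all $y\in Y$.
\end{theorem}

This is stated in \cite{Sawin} for $\F_\ell$-coefficients, and the $\ell$-adic case follows by reduction, as noted there. Over $\mathbb C$ it is due to Massey \cite{Massey}.

If $P$ is a perverse sheaf on $\A^M$ that is equivariant for scaling by $\Gm$, we write $\deg CC(P)$ for the degree of $CC(P)$ as a cycle on $T^*\A^M=\A^{2M}$. This degree is multiplicative in external products.

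\begin{definition}\label{conductor}
For a sheaf $K$ on $\PP^{n-1}$, let $\widehat K$ be its pullback to $\A^n_k\setminus\{0\}$, extended by zero to $\A^n_k$. The \emph{conductor} $\cond(K)$ is the maximum of $\sum_i\deg CC({}^p\mathcal H^i(\widehat K))$ and the dimensions of the stalks of $K$.
\end{definition}

From now on we fix $n\geq3$, $d$, $f$, $Z$ and the $K_\varpi$ as in Theorem \ref{twisted}. Let $a_1,\dots,a_N\in k$ be the roots of $f$. Base change along $t\mapsto a_i$ gives a variety $Z_i\subseteq\PP^{n-1}_k$ and a sheaf $K_i$.

\begin{definition}
Let $S$ be the Weil restriction of $Z$ from $R/f$ to $\F_q$, and let $m=\dim S$. Thus $S(\F_q)=Z(R/f)$ and $S_k=\prod_iZ_i$. Let $\K$ be the tensor induction of the $K_\varpi$ to $S$. It has weights $\leq0$, its pullback to $S_k$ is $K_1\boxtimes\dots\boxtimes K_N$, and its trace function $t_\K$ equals $t_K$ on $S(\F_q)$.
\end{definition}

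We view points of $\PP^{n-1}$ as linear forms up to scalars. For $y=(y_i)\in S(k)$, let
\[\Lambda_y=\{v\in k[t]^n:y_i(v(a_i))=0\text{ for all }i\}.\]
This agrees with Definition \ref{hecke-point} after extending scalars. We use the same notation over other extensions of $\F_q$.

\begin{definition}
For $r\geq1$, let $\Bun^r$ be the stack of $\SL_n$-bundles on $\PP^1$ trivialized on the divisor $r\cdot\infty$. It is smooth of dimension $(n^2-1)(r-1)$. For $g\in\SL_n(k((t^{-1})))$, let $\pi_g\colon S_k\to\Bun^r_k$ send $y$ to the bundle which has sections $\Lambda_y$ over $\A^1$ and is framed at $\infty$ by the columns of $\alpha g$. Its determinant is trivialized by $f$.
\end{definition}

If $g\in G$, then $\pi_g$ is defined over $\F_q$. The isomorphism classes in $\Bun^r(\F_q)$ are the $G_r$-orbits on $\X$, and $\pi_g(x)$ is the orbit of $g^{-1}\lambda_x$. By the Siegel mass formula \cite{HN}, the orbit corresponding to an object $b$ has measure
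\begin{equation}\label{mass}
\frac{\vol(G_r)}{\#\Aut(b)},\qquad\text{where}\quad\vol(G_r)=q^{-\dim\Bun^r}\prod_{i=1}^{n-1}(1-q^{-i}).
\end{equation}
We will often use that $\deg g^{-1}\leq(n-1)\deg g$ when $\det g=1$, and that $\deg\alpha+\deg\alpha^{-1}\leq1$.

Our theorems are trivial when $N$ is bounded in terms of $n$, $d$ and $q$, so we assume that $N$ is large. We put
\begin{equation}\label{ch}
c=\Big\lfloor\frac N{7n^4}\Big\rfloor-1,\qquad h=\Big\lfloor\frac c{7n}\Big\rfloor.
\end{equation}

\section{Smoothness of the map to the moduli of bundles}

In this section we work over $k$. We show that $\pi_g$ is submersive outside a set of codimension greater than $c$.

Give $\gl_n$ the trace form. For $z\in\PP^{n-1}$, let $\pp(z)\subset\gl_n$ be the stabilizer of $\ker z$, and let
\[\nn(z)=\pp(z)^\perp=\{v\otimes z:z(v)=0\}.\]
The tangent space of $\PP^{n-1}$ at $z$ is $\gl_n/\pp(z)$, and the cotangent space is $\nn(z)$.

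\begin{lemma}\label{linear}
Let $M\subseteq\gl_n(k)$ be a subspace of dimension at least $2$, and let $z$ be a generic point of $Z_i$ over $k$. Then $\dim(M^\perp\cap\nn(z))\leq n-2$, and at least one of $M\cap\nn(z)$ and $M^\perp\cap\nn(z)$ is zero.
\end{lemma}

\begin{proof}
If $\nn(z)\subseteq M^\perp$, then $M\subseteq\pp(z)$, so every point of $Z_i$ is a left eigenvector of every $X\in M$. Being irreducible, $Z_i$ lies in a single eigenspace of $X$. Since $Z_i$ lies in no hyperplane, $X$ is scalar. This contradicts $\dim M\geq2$.

Suppose that both intersections are nonzero. As $M$ is defined over $k$, the same holds at every generic point. Take independent generic points $z,z'$, and nonzero elements $v\otimes z$ of $M$ and $v'\otimes z'$ of $M^\perp$, rational over $k(z)$ and $k(z')$ respectively. Their pairing $z(v')z'(v)$ must vanish. But $z'$ is generic over $k(z)$ and $Z_i$ lies in no hyperplane, so $z'(v)\neq0$. In the same way $z(v')\neq0$, a contradiction.
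\end{proof}

For each $i$, fix a smooth dense open subset $Z_i^\circ\subseteq Z_i$ on which $K_i$ is lisse. For a geometric point $y$ of $S$, let $I(y)=\{i:y_i\in Z_i^\circ\}$.

Let $X$ be a matrix of rational functions. In a basis in which $y_i$ is the last coordinate, $\Lambda_y$ is spanned near $a_i$ by $e_1,\dots,e_{n-1},(t-a_i)e_n$. Two things follow. If $X$ preserves $\Lambda_y$ near $a_i$, then it has at most a simple pole at $a_i$, with residue in $\nn(y_i)$. If $X$ is regular at $a_i$, then it preserves $\Lambda_y$ near $a_i$ if and only if $X(a_i)\in\pp(y_i)$.

\begin{definition}
We say that $X$ is \emph{conormal at $i$} for $y$ if $i\in I(y)$, the matrix $X$ preserves $\Lambda_y$ near $a_i$, and its residue at $a_i$ annihilates $T_{y_i}Z_i$.

Consider the set of $y\in S_k$ for which some nonscalar $X\in\End(\Lambda_y)$ of degree at most $c$ is conormal at every $i\in I(y)$. This set is constructible. Let $B$ be its closure.
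\end{definition}

\begin{proposition}\label{codimension}
The codimension of $B$ in $S_k$ is greater than $c$.
\end{proposition}

\begin{proof}
Suppose not. Then there are an algebraically closed field $\Omega\supseteq k$ and a point $y\in S(\Omega)$, with $k(y)$ of transcendence degree at least $m-c$, which admits a matrix $X_0$ as in the definition. Let $J$ be the set of $i$ such that $y_i$ is generic in $Z_i$ over $k(y_1,\dots,y_{i-1})$. At most $c$ indices lie outside $J$, and the $y_i$ with $i\in J$ are independent generic points. In particular $J\subseteq I(y)$.

We first construct a subspace of $\gl_n(\Omega(t))$ that is defined over $k(t)$. Let $V_y\subset\mathcal O_{\PP^1}^n$ be the subsheaf that has sections $\Lambda_y$ over $\A^1$ and equals $\mathcal O^n$ at $\infty$. Call $X\in\gl_n(\Omega(t))$ \emph{$s$-small} for $y$ if it satisfies two conditions: it has at most $s$ poles, with multiplicity, as a rational section of $\End(V_y)$; and it is conormal at all but at most $s$ indices. Let $M_s(y)$ be the $\Omega(t)$-span of the $s$-small matrices.

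These spaces increase with $s$, and $M_c(y)$ contains $1$ and $X_0$. Their dimensions are at most $n^2$, so there is an $s$ with
\begin{equation}\label{gap}
c\leq s\leq2n^2(c+1),\qquad M_s(y)=M_{s+2c+2}(y).
\end{equation}
Call this space $M$. It has dimension at least $2$.

Fix $i\in J$, and let $\sigma$ be an automorphism of $\Omega$ over $k(y_j:j\in J\setminus\{i\})$. The points $y$ and $\sigma y$ differ in at most $c+1$ coordinates. Near the corresponding roots $a_j$, both $V_y$ and $V_{\sigma y}$ lie between $(t-a_j)\mathcal O^n$ and $\mathcal O^n$, so the orders of pole of a matrix with respect to the two bundles differ by at most $2$. Therefore
\[\sigma M=M_s(\sigma y)\subseteq M_{s+2c+2}(y)=M,\]
and $\sigma M=M$ by dimension. Write the entries of the reduced echelon basis of $M$ in lowest terms, with monic denominators. Their coefficients are fixed by all such $\sigma$, so they are algebraic over $k(y_j:j\in J\setminus\{i\})$. This holds for each $i\in J$, and the $y_j$ with $j\in J$ are independent, so the coefficients lie in $k$. Thus $M$ is defined over $k(t)$.

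Next we compare the subbundles $\mathcal M=M\cap\End(V_y)$ and $\mathcal M_0=M\cap\End(\mathcal O^n)$. They agree away from the $a_i$, and $\deg\mathcal M_0\leq0$. Let $\overline M_i\subseteq\gl_n$ be the fiber of $\mathcal M_0$ at $a_i$, which is defined over $k$. Let $E_i\subseteq\overline M_i\cap\nn(y_i)$ be the space of residues at $a_i$ of local sections of $\mathcal M$. At $a_i$, the quotient $\mathcal M/(\mathcal M\cap\mathcal M_0)$ is $E_i$, and $\mathcal M_0/(\mathcal M\cap\mathcal M_0)$ is the image of $\overline M_i$ in $\gl_n/\pp(y_i)$. Hence
\begin{equation}\label{degree}
\deg\mathcal M\leq\sum_{i=1}^N\epsilon_i,\qquad\epsilon_i=\dim E_i+\dim\big(\overline M_i^\perp\cap\nn(y_i)\big)-(n-1).
\end{equation}
We always have $\epsilon_i\leq n-1$. For $i\in J$, Lemma \ref{linear} gives $\epsilon_i\leq0$, with equality only if $E_i=\nn(y_i)$. In particular $\deg\mathcal M\leq nc$.

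Finally, choose a basis $(X_j)$ of $M$ consisting of $s$-small matrices, with polar divisors $D_j$. It gives an injection $\bigoplus_j\mathcal O(-D_j)\to\mathcal M$. So $\deg\mathcal M\geq-n^2s$, and the cokernel has length at most $nc+n^2s$. Discard the indices outside $J$, those for which $a_i$ is in the support of the cokernel, and those at which some $X_j$ is not conormal. At least $N-(n+1)c-2n^2s$ indices remain.

At a remaining index $i$, the $X_j$ generate $\mathcal M$ near $a_i$, so $E_i$ annihilates $T_{y_i}Z_i$. This tangent space is nonzero because $Z_i$ is not a point. So $E_i\neq\nn(y_i)$ and $\epsilon_i\leq-1$. Now \eqref{degree} gives
\[-n^2s\leq nc-\big(N-(n+1)c-2n^2s\big).\]
By \eqref{gap}, it follows that $N\leq(2n+1)c+6n^4(c+1)<7n^4(c+1)$. This contradicts \eqref{ch}.
\end{proof}

In the next lemma, $g$ may vary over an affine space $T$, meaning that its entries lie in $\mathcal O(T)((t^{-1}))$. Then $\pi_g$ is a map $S_k\times T\to\Bun^r_k$.

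\begin{lemma}\label{smoothness}
Suppose that $r+n\deg g+1\leq c$. Let $y\in S(k)\setminus B$, and put $S'=\prod_{i\notin I(y)}Z_i$. Then the map
\[S_k\times T\longrightarrow\Bun^r_k\times S'\times T\]
given by $\pi_g$ and the projections is smooth along $\{y\}\times T$. In particular, when $T$ is a point, $\pi_g$ is flat outside $B$.
\end{lemma}

\begin{proof}
Near $\{y\}\times T$, the source and target are both smooth over $S'\times T$. So we may take $T$ to be a point, and it suffices to show that the derivative
\[\bigoplus_{i\in I(y)}T_{y_i}Z_i\longrightarrow H^1\big(\PP^1,\mathfrak{sl}(V)(-r\infty)\big)\]
is surjective, where $V=\pi_g(y)$.

By Serre duality, a linear form on the target is a global section of $(\End(V)/\mathcal O)\otimes\Omega^1(r\infty)$. Write it as $X\,dt$, where $X\in\End(\Lambda_y)$ is defined up to adding a scalar polynomial. Modulo scalars, $(\alpha g)^{-1}X\alpha g$ has degree at most $r$, so $X$ has degree at most $r+n\deg g+1\leq c$ modulo scalars. After subtracting the polynomial part of $X_{11}$, we have $\deg X\leq c$.

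Move $y_i$ to first order by $\xi\in\mathfrak{sl}_n$. Up to sign, the resulting deformation of $V$ is the class of the principal part $\xi$ at $a_i$, and its pairing with $X\,dt$ is $\operatorname{tr}(\xi\operatorname{res}_{a_i}X)$. Thus, if our linear form kills the image of the derivative, then $X$ is conormal at every $i\in I(y)$. Since $y\notin B$, the matrix $X$ is then scalar, and the linear form is zero.
\end{proof}

\section{A bound for Betti numbers of cones}

For a perverse sheaf $P$ on $\PP^L$, let $\eta$ and $\eta'$ be the hyperplane classes of $\PP^L$ and of its dual, and put
\[\rho_a(P)=\int_{\PP CC(P)}\eta^a\eta'^{\,L-1-a}\quad(0\leq a<L),\qquad\rho(P)=\sum_a\rho_a(P).\]
These numbers are nonnegative. The important feature of the next lemma is that the bound does not involve $L$.

\begin{lemma}\label{hyperplane}
Let $P$ be a perverse sheaf on $\PP^L_k$ whose support has dimension at most $e<L$. For every hyperplane $H$, we have $b_c(\PP^L\setminus H,P)\leq8^{e+1}\rho(P)$.
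\end{lemma}

\begin{proof}
The restriction of $P[-a]$ to a general linear subspace of codimension $a$ is perverse. Let $\chi_a$ be its Euler characteristic and $b_a$ its total Betti number. We claim that
\[\chi_a=\sum_{j=0}^{e-a}(-1)^j(j+1)\rho_{a+j}(P).\]
Note that $\rho_a(P)=0$ for $a>e$. By the restriction and index formulas, $\chi_a$ is a linear function of the class of $\PP CC(P)$ in the Chow group of the incidence variety. That group has rank $L$, and the projectivized conormal varieties of $\PP^0,\dots,\PP^{L-1}$ form a basis dual to the $\rho_a$. So it is enough to check the claim for shifted constant sheaves on linear subspaces, where it is clear. In particular $|\chi_a|\leq(e+1)\rho(P)$.

By the weak Lefschetz theorem and its dual, the Betti numbers of the $a$th section in nonzero degrees sum to at most $2b_{a+1}$. Hence $b_a\leq|\chi_a|+4b_{a+1}$. Since $b_{e+1}=0$, we obtain
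\begin{equation}\label{generic}
b_a\leq\tfrac13(e+1)4^{e+1}\rho(P).
\end{equation}

Now let $P'$ be the Radon transform of $P$. Its stalk at $H$ is $R\Gamma(H,P)[L-1]$. By Artin's affine vanishing theorem \cite[4.1]{BBD} and duality, ${}^p\mathcal H^i(P')$ is constant for $i\neq0$. So $C=CC({}^p\mathcal H^0(P'))$ satisfies $\PP(C)=\PP CC(P)$. The generic ranks of all the ${}^p\mathcal H^i(P')$ sum to $b_1$. Theorem \ref{stalks} therefore gives
\[b_c(H,P)\leq b_1+\sum_{j=0}^{L-1}\gamma^j_C(H).\]

To compute $\gamma^j_C(H)$, take a general linear subspace $\Pi\subseteq\PP^L$ of dimension $j+1$, and use the subbundle whose projectivized fiber at a hyperplane $H'$ is $\Pi\cap H'$. The resulting cycle on the dual projective space is effective of degree $\rho_{L-1-j}(P)$. Its multiplicity at $H$ is at most its degree, so $b_c(H,P)\leq b_1+\rho(P)$. Thus $b_c(\PP^L\setminus H,P)\leq b_0+b_1+\rho(P)$, and the lemma follows from \eqref{generic}.
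\end{proof}

\begin{proposition}\label{cones}
Let $P$ be a $\Gm$-equivariant perverse sheaf on $\A^M_k$, where $M\geq1$. Let $Y$ be the common zero set of $l\geq1$ forms $F_1,\dots,F_l$ of degree $D\geq1$. Then
\[b_c(\A^M\setminus Y,P)\leq(3D+6)^{2(M+l)}\deg CC(P).\]
\end{proposition}

\begin{proof}
Put $M'=M+l$, and consider the form $\Phi=\sum_j\beta_jF_j$ of degree $D+1$ on $\A^M\times\A^l$. We may assume that $\Phi\neq0$. Let $P_1=P\boxtimes\Ql[l]$, so that $\deg CC(P_1)=\deg CC(P)$. Away from the origin, $P_1[-1]$ descends to a perverse sheaf $P_2$ on $\PP^{M'-1}$. The set $\{\Phi\neq0\}\subset\A^{M'}$ is both an affine space bundle over $(\A^M\setminus Y)\times\Gm$ and a $\Gm$-torsor over $\PP^{M'-1}\setminus\{\Phi=0\}$. Therefore
\[2\,b_c(\A^M\setminus Y,P)=b_c(\{\Phi\neq0\},P_1)\leq2\,b_c(\PP^{M'-1}\setminus\{\Phi=0\},P_2).\]
Let $P_3$ be the pushforward of $P_2$ by the Veronese embedding of degree $D+1$. By Lemma \ref{hyperplane}, we get $b_c(\A^M\setminus Y,P)\leq8^{M'}\rho(P_3)$.

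It remains to bound $\rho(P_3)$. Each component $C$ of $CC(P_1)$, other than the cotangent space at the origin, gives a component of $\PP CC(P_3)$ with the same multiplicity, and all components arise in this way. The component given by $C$ consists of the pairs $([x],[\Psi])$, with $\Psi$ a form of degree $D+1$, such that
\[\Psi(x)=0,\qquad(x,d\Psi(x))\in C.\]
The affine cone over it in the variables $(x,\Psi)$ is a component of the affine variety defined by these conditions. Introduce a variable $\xi$ with $(x,\xi)\in C$. We then impose the $M'$ equations $\xi=d\Psi(x)$, of degree $D+1$, and the equation $\Psi(x)=0$, of degree $D+2$. By B\'ezout's inequality, the cone has degree at most $(D+2)^{M'+1}\deg C$.

The degree of the affine cone over a subvariety of a product of two projective spaces is the sum of its bidegrees. The Veronese embedding multiplies each bidegree by at most $(D+1)^{M'-1}$. Hence $\rho(P_3)\leq(D+2)^{2M'}\deg CC(P)$, which proves the proposition.
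\end{proof}

We now introduce the sums to which this will be applied. For $Q=q^e$, let $\X_Q$ be the space of lattices over $\F_Q[t]$. Each $y\in S(\F_Q)$ has a Hecke point $\lambda_y\in\X_Q$. Let $\varphi_r$ be the indicator function of the orbit of the standard lattice under the congruence subgroup of level $r$. For $g\in\SL_n(\F_Q((t^{-1})))$, write $(g\varphi)(\lambda)=\varphi(g^{-1}\lambda)$, and put
\[F_{r,Q}(g)=Q^{-m}\sum_{y\in S(\F_Q)}t_\K(y)\,(g\varphi_r)(\lambda_y).\]
From here on, $C$ denotes a constant depending only on $n$ and $d$, which may change from line to line.

\begin{lemma}\label{eigenvalues}
Let $r\geq1$ and $g\in G$, with $\deg g\leq N$. There are at most $C^N$ complex numbers $\omega_j$, and signs, such that for all $Q=q^e$,
\[\#(\F_Q[t]/f)^\times\cdot Q^m\,F_{r,Q}(g)=\sum_j\pm\,\omega_j^e.\]
\end{lemma}

\begin{proof}
We have $(g\varphi_r)(\lambda_y)=1$ if and only if $\Lambda_y$ has a basis whose matrix $\gamma$ satisfies
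\begin{equation}\label{ball}
\deg\big((\alpha g)^{-1}\gamma-1\big)\leq-r.
\end{equation}
Such a basis is unique, because $r\geq1$. Conversely, let $\gamma$ be any polynomial matrix satisfying \eqref{ball} whose columns lie in $\Lambda_y$. Then $\det\gamma$ is monic of degree $N$ and vanishes at every $a_i$, so it equals $f$, and $\gamma$ is a basis.

The polynomial matrices satisfying \eqref{ball} form either the empty set, in which case there is nothing to prove, or an affine space $\gamma_0+U$ of dimension $O_n(N)$. Let $\widehat Z_i\subseteq\A^n$ be the affine cone over $Z_i$, and let $W$ be the variety of tuples
\[(x_1,\dots,x_N,\gamma)\in\widehat Z_1\times\dots\times\widehat Z_N\times(\gamma_0+U),\qquad x_i\circ\gamma(a_i)=0\text{ for all }i.\]
Both $W$ and $\widehat\K=\widehat K_1\boxtimes\dots\boxtimes\widehat K_N$ descend to $\F_q$. The left side of the lemma is the sum of the trace function of $\widehat\K$ over $W(\F_Q)$. By the trace formula, it suffices to show that $b_c(W,\widehat\K)\leq C^N$.

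To make the equations homogeneous, replace $\gamma$ by $\tau\gamma_0+\gamma_1$, with $\tau\in\A^1$ and $\gamma_1\in U$. This defines a closed cone $Y_1$ in an affine space $\A^M$ with $M=O_n(N)$. Let $Y_2=Y_1\cap\{\tau=0\}$. Then $Y_1\setminus Y_2\cong W\times\Gm$, so
\[b_c(W,\widehat\K)\leq b_c(\A^M\setminus Y_1,\widehat\K)+b_c(\A^M\setminus Y_2,\widehat\K).\]
Each $\widehat Z_i$ is the zero set of $n$ forms of degree $d$. After taking powers, $Y_1$ and $Y_2$ are zero sets of $O_n(N)$ forms of degree $2d$. The pullback of $\widehat\K$ to $\A^M$ is an iterated extension of shifts of the equivariant perverse sheaves
\[{}^p\mathcal H^{j_1}(\widehat K_1)\boxtimes\dots\boxtimes{}^p\mathcal H^{j_N}(\widehat K_N)\boxtimes\Ql[1+\dim U].\]
The degrees of their characteristic cycles sum to at most $\prod_i\cond(K_i)\leq d^N$. Proposition \ref{cones} now gives the required bound.
\end{proof}

\section{Invariance under elementary matrices}

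In this section, $Q=q^e$ ranges over the powers of $q$. Implied constants may depend on all the data defined over $\F_q$, including $f$, but not on $e$ or on points over $\F_Q$. A \emph{virtual lisse sheaf} $\mathcal L$ is an integer combination of mixed lisse sheaves, and $t_{\mathcal L}$ is its trace function.

\begin{lemma}\label{lisse}
Let $g$ be a family of matrices of determinant one over an affine space $T$ over $\F_q$, with $r+n\deg g+1\leq c$. There is a virtual lisse sheaf $\mathcal L$ on $T$ such that, for all $Q$ and all $a\in T(\F_Q)$,
\[F_{r,Q}(g(a))=t_{\mathcal L}(a)+O(Q^{-c/2}).\]
\end{lemma}

\begin{proof}
The trivial bundle with its standard level structure is a locally closed point of $\Bun^r$ with no automorphisms. Let $\mathcal D$ be the extension by zero of $\Ql$ from this point, and let $\mathcal G=\K\otimes\pi_g^*\mathcal D$ on $S\times T$. Let $\operatorname{pr}\colon S\times T\to T$ be the projection, which is proper. Then $Q^mF_{r,Q}(g(a))$ is the trace function of $R\operatorname{pr}_*\mathcal G$. By Deligne's theorem \cite{WeilII}, $R^j\operatorname{pr}_*\mathcal G$ is mixed of weights $\leq j$. So it is enough to show that this sheaf is lisse for $j>2m-c$.

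Let $y\notin B$. Near $\{y\}\times T$, the sheaf $\mathcal G$ is the tensor product of a lisse sheaf with the pullback of
\[\mathcal D\boxtimes\big(\boxtimes_{i\notin I(y)}K_i\big)\boxtimes\Ql\]
by the smooth map of Lemma \ref{smoothness}. A constant family is universally locally acyclic \cite[Th.\ finitude, 2.16]{SGA}. Hence $\operatorname{pr}$ is universally locally acyclic relative to $\mathcal G$ outside $B\times T$.

Pull back to any strictly henselian trait mapping to $T_k$. The complex $R\Phi\,\mathcal G$ of vanishing cycles is supported on $B$. Since $\mathcal G$ is a sheaf, $R^i\Phi\,\mathcal G$ also has support of dimension at most $m-i$, by \cite[4.4.2]{BBD}. By Proposition \ref{codimension}, the cohomology of $R\Phi\,\mathcal G$ therefore vanishes in degrees greater than $m+(m-c-1)$. So all specialization maps for $R^j\operatorname{pr}_*\mathcal G$ are isomorphisms when $j>2m-c$, and these sheaves are lisse.
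\end{proof}

The following standard lemma lets us pass from an average to a single point.

\begin{lemma}\label{weights}
Let $\mathcal L$ be a virtual lisse sheaf on an affine space $T$ over $\F_q$. Suppose that the average of $|t_{\mathcal L}|^2$ over $T(\F_Q)$ is $O(Q^w)$. Then $t_{\mathcal L}(a)=O(Q^{w/2})$ for all $a\in T(\F_Q)$.
\end{lemma}

\begin{proof}
Write $\mathcal L=\sum n_i\mathcal F_i$ with $n_i\neq0$, where the $\mathcal F_i$ are distinct irreducible lisse sheaves. Each is pure \cite{WeilII}. Let $w'$ be the largest weight that occurs. We must show that $w'\leq w$.

By the trace formula and Deligne's theorem, the average of $Q^{-w'}|t_{\mathcal L}|^2$ is
\[\sum_{i,j}n_in_j\operatorname{tr}\big(\operatorname{Frob}_q^e\mid(\mathcal F_i\otimes\mathcal F_j^\vee)_{\pi_1(T_k)}\big)+o(1),\]
where $i$ and $j$ run over the sheaves of weight $w'$. The eigenvalues here have absolute value one. Since $\mathcal F_i\otimes\mathcal F_j^\vee$ is semisimple, Schur's lemma shows that the eigenvalue $1$ occurs once if $i=j$ and does not occur otherwise. The Ces\`aro mean in $e$ of the expression is thus $\sum n_i^2>0$. So the expression does not tend to zero, and $w'\leq w$.
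\end{proof}

We write $u_{ij}(z)=1+zE_{ij}$, with $i\neq j$, for an elementary matrix. The next lemma is the only place where we need $n\geq3$.

\begin{lemma}\label{orthogonal}
Let $u=u_{13}(z)$ and $\psi=u\varphi_r-\varphi_r$. If $a\neq a'$ are elements of $\F_Q((t^{-1}))$ with $\deg(a-a')\geq r+\deg z$, then $u_{23}(a)\psi$ and $u_{23}(a')\psi$ are orthogonal in $L^2(\X_Q)$.
\end{lemma}

\begin{proof}
We may assume that $a'=0$. Put $v=u_{23}(a)$, and put $w_j=u_{12}(jz/a)$ for $j\in\F_p$. The matrix $w_j$ fixes $\varphi_r$ and commutes with $u$, so it fixes $\psi$. We also have $w_jv=vu^jw_j$. Therefore
\[\langle v\psi,\psi\rangle=\langle w_jv\psi,w_j\psi\rangle=\langle vu^j\psi,\psi\rangle.\]
Since $u^p=1$, we have $\sum_{j\in\F_p}u^j\psi=0$. Summing over $j$ gives $p\langle v\psi,\psi\rangle=0$.
\end{proof}

\begin{proposition}\label{invariance}
Let $g\in G$, and let $u\in G$ be an elementary matrix. Suppose that $r$, $\deg g$ and $\deg u$ are all at most $h$. Then
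\[|F_{r,q}(gu)-F_{r,q}(g)|\leq C^Nq^{-h/2}.\]
\end{proposition}

\begin{proof}
After renaming indices, we may assume that $u=u_{13}(z)$. Let $T\cong\A^h$ be the space of polynomials spanned by $t^{2h},\dots,t^{3h-1}$. With $\psi$ as in Lemma \ref{orthogonal}, put
\begin{align*}
\Delta_Q(a)&=F_{r,Q}\big(g\,u_{23}(a)\,u\big)-F_{r,Q}\big(g\,u_{23}(a)\big)\\
&=Q^{-m}\sum_{y\in S(\F_Q)}t_\K(y)\,\psi_a(\lambda_y),\qquad\text{where }\psi_a=g\,u_{23}(a)\,\psi.
\end{align*}
We want to bound $\Delta_q(0)$.

First we bound $\Delta_Q$ on average. The functions $\psi_a$, for $a\in T(\F_Q)$, are bounded by $1$, and they are pairwise orthogonal by Lemma \ref{orthogonal}. Both families of matrices above have degree at most $5h$. So every $\psi_a$ is invariant under the congruence subgroup of level $r'=r+5nh$, and $r'+1\leq c$ by \eqref{ch}.

By Proposition \ref{codimension}, the points of $B$ contribute $O(Q^{-c})$ to $\Delta_Q(a)$. By Lemma \ref{smoothness}, the map $\pi_1\colon S\to\Bun^{r'}$ is flat outside $B$, so there its fibers have dimension $m-\dim\Bun^{r'}$. The fibers that have an $\F_Q$-point all occur in the finite type family $S\times_{\Bun^{r'}}S\to S$. Hence, uniformly in $b\in\Bun^{r'}(\F_Q)$,
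\[\#\{y\in S(\F_Q)\setminus B:\pi_1(y)\cong b\}\ll\frac{Q^{m-\dim\Bun^{r'}}}{\#\Aut(b)}.\]
By \eqref{mass} over $\F_Q$, the right side is at most a constant times $Q^m$ times the measure of the orbit $b$. Since $t_\K=O(1)$, there is a function $\theta_Q=O(1)$ on $\X_Q$, independent of $a$, such that
\[\Delta_Q(a)=\langle\psi_a,\theta_Q\rangle+O(Q^{-c}).\]
Bessel's inequality gives $\sum_a|\langle\psi_a,\theta_Q\rangle|^2=O(1)$. So the average of $|\Delta_Q|^2$ over $T(\F_Q)$ is $O(Q^{-h})$.

Next we pass to $a=0$. By Lemma \ref{lisse}, applied to both families, $\Delta_Q=t_{\mathcal L}+O(Q^{-c/2})$ for a virtual lisse sheaf $\mathcal L$ on $T$. As $h\leq c$, Lemma \ref{weights} gives
\[\Delta_Q(0)=O(Q^{-h/2}).\]

Finally we control the constant. By Lemma \ref{eigenvalues},
\[\#(\F_Q[t]/f)^\times\cdot Q^m\,\Delta_Q(0)=\sum_j\pm\,\omega_j^e,\]
with at most $C^N$ terms. Cancel equal terms of opposite sign. The sum is $O(Q^{N+m-h/2})$ for all $e$, so considering the poles of its generating series shows that each remaining term has $|\omega_j|\leq q^{N+m-h/2}$. Now take $e=1$ and use $\#(R/f)^\times\geq(q/2)^N$.
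\end{proof}

\section{Application to equidistribution and to heights}

\begin{proof}[Proof of Theorems \ref{main} and \ref{twisted}]
Theorem \ref{main} is the case of constant sheaves, with $d$ replaced by $\max(d,2)$. So we prove Theorem \ref{twisted}. Consider the complex measure
\[\nu=q^{-m}\sum_{x\in Z(R/f)}t_K(x)\,[\lambda_x]\]
on $\X$, where $[\lambda]$ denotes a point mass. Then $\nu(g\varphi_r)=F_{r,q}(g)$. We have $|t_K|\leq d^N$. By the Lang--Weil estimate, if $q$ is large in terms of $n$ and $d$, then
\begin{equation}\label{lang-weil}
2^{-N}q^m\leq\#Z(R/f)\leq2^Nq^m.
\end{equation}
In particular $|\nu|(\X)\leq C^N$.

There is an integer $A=A(n)\geq1$ such that every $g\in G$ is a product of at most $A$ elementary matrices of degree at most $n\deg g$. To see this, use the Cartan decomposition. Elements of $\SL_n(\F_q[[t^{-1}]])$ are handled by row reduction over a local ring. The diagonal factor is a product of $n-1$ blocks $\operatorname{diag}(t^j,t^{-j})$ with $|j|\leq n\deg g$, and each block is a product of six elementary matrices with off-diagonal entries $\pm1$ or $\pm t^{\pm j}$.

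Put $s=\lfloor h/(12An^3)\rfloor$ and $r=(n+1)s$. Applying Proposition \ref{invariance} at most $A$ times gives
\begin{equation}\label{translates}
|\nu(g\varphi_r)-\nu(\varphi_r)|\leq C^Nq^{-h/2}\qquad\text{whenever }\deg g\leq s.
\end{equation}
Let $\kappa=\nu(\varphi_r)/\mu(\varphi_r)$. We will compare $\nu$ with $\kappa\mu$ on $G_s$-orbits.

Suppose that $\deg g\leq s$. Then $gG_rg^{-1}\subseteq G_s$, so $G_sg$ is a disjoint union of at most $q^{n^3s}$ cosets $g'G_r$, each with $\deg g'\leq s$. Since $G_r\cap\Gamma$ is trivial, the sum of the functions $g'\varphi_r$ takes the value $\#(g''\Gamma\cap G_sg)$ at $g''\Gamma$. It is thus a positive integer multiple of the indicator function of the orbit $\mathcal O=G_sg\Gamma/\Gamma$. By \eqref{translates} and the invariance of $\mu$,
\[|\nu(\mathcal O)-\kappa\mu(\mathcal O)|\leq C^Nq^{n^3s-h/2}.\]
The coset $G_sg$ depends only on the coefficients of $g$ in degrees greater than $-ns$, so there are at most $q^{2n^3s}$ such orbits.

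Let $\mathcal Y\subset\X$ be the set of lattices that contain a nonzero vector of degree less than $-s/n$. It is $G_s$-invariant. The degrees of the vectors in a reduced basis of a lattice in $\X$ sum to zero. So a lattice outside $\mathcal Y$ has the form $gR^n$ with $g\in G$ and $\deg g\leq s$. Therefore
\begin{equation}\label{bulk}
\sum_{\mathcal O\subseteq\X\setminus\mathcal Y}|\nu(\mathcal O)-\kappa\mu(\mathcal O)|\leq C^Nq^{3n^3s-h/2}\leq C^Nq^{-s}.
\end{equation}

We next bound the mass of $\mathcal Y$. Siegel's mean value formula gives $\mu(\mathcal Y)\ll_{n,q}q^{-s}$. Let $S_{\mathcal Y}\subseteq S$ be the closed set of $y$ for which $\alpha^{-1}\Lambda_y$ contains a nonzero vector of degree less than $-s/n$. For such $y$, the bundle $V=\pi_1(y)$ has one line summand of degree greater than $s/n$ and another of negative degree. So $h^1(\End V)\geq s/n$, and this is the codimension of its splitting stratum in $\Bun^1$. By Proposition \ref{codimension} and Lemma \ref{smoothness}, we get $\dim S_{\mathcal Y}\leq m-s/n$.

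The inverse image of $S_{\mathcal Y}$ in $\prod_i(\widehat Z_i\setminus\{0\})$ is the projection of the set of $(x_1,\dots,x_N,v)$ with
\[x_i\in\widehat Z_i\setminus\{0\},\qquad0\neq v\in k[t]^n,\qquad\deg(\alpha^{-1}v)<-s/n,\qquad x_i(v(a_i))=0.\]
By B\'ezout's inequality, the components of its closure have total degree at most $(2d)^N$. An affine variety of dimension at most $j$ has at most $q^j$ times its total degree points over $\F_q$. Dividing by $\#(R/f)^\times\geq(q/2)^N$, we find that $\#S_{\mathcal Y}(\F_q)\leq C^Nq^{m-s/n}$. Hence
\begin{equation}\label{cusp}
|\nu|(\mathcal Y)\leq C^Nq^{-s/n}.
\end{equation}

Since $N$ is large, $\mu(\mathcal Y)\leq1/2$, and \eqref{bulk} shows that $|\kappa|\leq C^N$. Combining \eqref{bulk}, \eqref{cusp} and the bound for $\mu(\mathcal Y)$, we obtain
\[|\nu(\varphi)-\kappa\mu(\varphi)|\ll_{n,q}C^Nq^{-s/n}\|\varphi\|_\infty\]
for every bounded $G_s$-invariant function $\varphi$. Apply this to $\varphi-\int\varphi\,d\mu$, and use \eqref{lang-weil} to replace $q^m$ by $\#Z(R/f)$.

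By \eqref{ch}, there is $\delta\in(0,1)$, depending only on $n$, such that $s/n\geq2\delta N$ for large $N$. The test functions in the theorem are then $G_s$-invariant. Choose $q_0$ so that \eqref{lang-weil} holds and $C\leq q_0^\delta$. Then $C^Nq^{-s/n}\leq|f|^{-\delta}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heights}]
Let $d_1\geq\dots\geq d_n$ be the degrees of the vectors in a reduced basis of $\Lambda_x$, so that $\sum d_j=N$. The vectors of $R^n$ that are congruent to a multiple of $x$ form $f$ times the dual lattice of $\Lambda_x$. Thus $\hgt(x)=N-d_1$. If $H\geq(1-1/n)N$, then both proportions equal $1$, so assume that $H<(1-1/n)N$.

Let $\mathcal U\subseteq\X$ be the set of $\lambda$ such that a reduced basis of $\alpha\lambda$ contains a vector of degree at least $N-H$. It is invariant under $G'=\alpha^{-1}\SL_n(\F_q[[t^{-1}]])\alpha$, which contains $G_1$. By Theorem \ref{main}, applied to $Z$ and to $\PP^{n-1}$, both proportions in the corollary equal $\mu(\mathcal U)+O(|f|^{-\delta})$. It therefore suffices to show that $\mu(\mathcal U)\gg|f|^{-\delta/2}$.

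Take $d_1=N-H$, and take $d_2,\dots,d_n$ as nearly equal as possible with sum $H$. Let $V=\bigoplus_j\mathcal O(-d_j)$. Then
\[h^1(\End V)\leq\sum_j(d_1-d_j)=(n-1)N-nH\leq\delta N/2.\]
The set $\mathcal U$ contains a $G'$-orbit whose stabilizer embeds in $\Aut(V)$, and so has order at most $q^{n^2+h^1(\End V)}$. By \eqref{mass}, $\vol(G')\geq\vol(G_1)\gg1$. This orbit therefore has measure $\gg_{n,q}|f|^{-\delta/2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{CCG} M.-C. Chang, J. Cilleruelo, M. Z. Garaev, J. Hern\'andez, I. E. Shparlinski and A. Zumalac\'arregui, \emph{Points on curves in small boxes and applications}, arXiv:1111.1543.

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).

\bibitem{SGA} P. Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

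\bibitem{WeilII} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{EMSS} M. Einsiedler, S. Mozes, N. Shah and U. Shapira, \emph{Equidistribution of primitive rational points on expanding horospheres}, Compos. Math. 152 (2016).

\bibitem{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).

\bibitem{Fouvry} \'E. Fouvry, \emph{Consequences of a result of N. Katz and G. Laumon concerning trigonometric sums}, Israel J. Math. 120 (2000).

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015).

\bibitem{GM} D. Goldstein and A. Mayer, \emph{On the equidistribution of Hecke points}, Forum Math. 15 (2003).

\bibitem{HN} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. 212 (1975).

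\bibitem{HT} R. Howe and E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001).

\bibitem{KM} B. Kerr and A. Mohammadi, \emph{Points on polynomial curves in small boxes modulo an integer}, arXiv:1803.10373.

\bibitem{Massey} D. B. Massey, \emph{Numerical invariants of perverse sheaves}, Duke Math. J. 73 (1994).

\bibitem{Saito} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).

\bibitem{SaitoProduct} T. Saito, \emph{Characteristic cycle of the external product of constructible sheaves}, Manuscripta Math. 154 (2017).

\bibitem{Sawin} W. Sawin, \emph{Bounds for the stalks of perverse sheaves in characteristic $p$ and a conjecture of Shende and Tsimerman}, with an appendix by J. Tsimerman, Invent. Math. 224 (2021); arXiv:1907.04850.

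\bibitem{SFFK} W. Sawin, A. Forey, J. Fres\'an and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

\bibitem{SS} W. Sawin and M. Shusterman, \emph{Short sums of trace functions over function fields and their applications}, arXiv:2512.24080.

\bibitem{ST} V. Shende and J. Tsimerman, \emph{Equidistribution on the space of rank two vector bundles over the projective line}, arXiv:1307.8237.

\bibitem{UYZ} N. Umezaki, E. Yang and Y. Zhao, \emph{Characteristic class and the $\varepsilon$-factor of an \'etale sheaf}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Venkatesh} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\end{thebibliography}

\end{document}
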